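\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\Zp{\mathbb{Z}_{p}}
\def\Qp{\mathbb{Q}_{p}}
\def\A{\mathcal{A}}
\newcommand{\ft}[1]{\widehat{1_{#1}}}

\begin{document}

\title[Fuglede's conjecture fails in $\mathbb{Q}_p^2$]{Fuglede's conjecture fails for compact open sets in $\mathbb{Q}_p^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every prime $p$ and every $d\ge 2$, the space $\Qp^d$ contains a compact open tile which is not spectral and a compact open spectral set which is not a tile. More generally, in a finite-dimensional vector space over a non-Archimedean local field, each of the two implications of Fuglede's conjecture holds if and only if the space is the line $\Qp$. The counterexamples in $\Qp^2$ come from finite Abelian $p$-groups of rank two.
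\end{abstract}

\maketitle

\section{Introduction}

Consider a locally compact Abelian group $G$ and a Borel set $\Omega\subset G$ whose Haar measure is finite and nonzero. One calls $\Omega$ {\em spectral} if $L^2(\Omega)$ has an orthogonal basis $\Lambda$ made of continuous characters of $G$, and then $\Lambda$ is a {\em spectrum} of $\Omega$. One calls $\Omega$ a {\em tile} if, for some $T\subset G$, the translates $\Omega+t$ ($t\in T$) cover almost every point of $G$ exactly once, and then $T$ is a {\em tiling complement} of $\Omega$. {\em Fuglede's conjecture in $G$} is the assertion that the tiles and the spectral sets of $G$ are the same.

Fuglede \cite{Fuglede} made this conjecture for $G=\R^d$. It is true for convex bodies \cite{LM}. Tao \cite{Tao} disproved it for $d\ge5$, and both implications were later disproved for $d\ge 3$ \cite{FMM,KMhadamard,KMtiles} and, recently, for $d=2$ by Zhang \cite{Zhang2}.

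On the field $\Qp$ of $p$-adic numbers the answer is positive. Fan, Fan and Shi \cite{FFS} showed that for a compact open subset of $\Qp$, being spectral, being a tile and being $p$-homogeneous are equivalent properties. Fan, Fan, Liao and Shi \cite{FFLS} then proved the conjecture for all Borel sets in $\Qp$, and Shi \cite{Shi} determined the spectral measures on $\Qp$.

For compact open sets in $\Qp^d$, the problem amounts to the conjecture in all the groups $(\Z/p^a\Z)^d$, $a\ge 1$. Spectral sets which do not tile are known in $(\Z/8\Z)^3$ \cite{KMhadamard} and in $(\Z/p\Z)^4$ for odd $p$ \cite{Aten,FS,Mattheus}, hence in $\Q_2^3$ and in $\Qp^4$. Tiles without spectra have been found in particular $p$-groups of larger rank; for instance, Fan and Kadir found one in $(\Z/2\Z)^{13}$, as reported in \cite{Kadowaki}. In rank two the known results for $p$-groups are positive: the conjecture holds in $(\Z/p\Z)^2$ \cite{IMP}, in $\Z/p^a\Z\times\Z/p\Z$ \cite{Zhang1} (see also \cite{FKL}) and in $(\Z/p^2\Z)^2$ \cite{Zhou}. Zhang's planar counterexamples lie in $\Z/60\Z\times\Z/12\Z$. They involve several primes and have no consequence for $\Qp^2$. To our knowledge, neither implication had been decided in $\Qp^2$ for any $p$.

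We settle the problem for all primes and all dimensions.

\begin{theorem}\label{main}
Let $p$ be a prime and $d\ge 2$. Then $\Qp^d$ contains\\
\indent {\rm (a)} a compact open tile which is not spectral;\\
\indent {\rm (b)} a compact open spectral set which is not a tile.
\end{theorem}

We also treat local fields of positive characteristic. The outcome is that the main theorems of \cite{FFS} and \cite{FFLS} characterize the $p$-adic line.

\begin{theorem}\label{local}
Let $K$ be a non-Archimedean local field and $d\ge1$. The following are equivalent:\\
\indent {\rm (a)} every compact open tile of $K^d$ is spectral;\\
\indent {\rm (b)} every compact open spectral set in $K^d$ is a tile;\\
\indent {\rm (c)} Fuglede's conjecture holds in $K^d$;\\
\indent {\rm (d)} $d=1$ and $K=\Qp$ for some prime $p$.
\end{theorem}

Here (d)$\Rightarrow$(c) is the theorem of \cite{FFLS}. Theorem \ref{main} follows from a stronger statement, in which the second factor stays bounded.

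\begin{theorem}\label{finite}
Let $p$ be a prime and $b\ge 58$, or let $p=2$ and $b\ge 6$. For all sufficiently large $a$, the group $\Z/p^a\Z\times\Z/p^b\Z$ contains a tile which is not spectral and a spectral set which is not a tile. The group $\Qp\times\Z/p^b\Z$ contains compact open sets of both kinds.
\end{theorem}

By \cite{Zhang1}, this is false for $b=1$. We have not optimized the number $58$, and we do not know the least admissible $b$. Our results also show that a finite Abelian $p$-group can satisfy one of the two implications only if it is nearly cyclic.

\begin{corollary}\label{cyclic}
For every prime $p$ there is a constant $c_p$ such that both implications of Fuglede's conjecture fail in every finite Abelian $p$-group which has no cyclic subgroup of index at most $c_p$.
\end{corollary}

The overall strategy comes from Kolountzakis and Matolcsi \cite{KMtiles} and Farkas, Matolcsi and M\'ora \cite{FMM}, and is related to the universal spectra of Lagarias and Wang \cite{LW}. One looks for a set whose tiling complements have no common spectrum, or whose spectra have no common tiling complement, and places these complements or spectra in different cosets inside a larger group. As in \cite{Zhang2}, one set will serve both purposes. Our contribution is to construct such a set in a $p$-group of rank two. There are two ingredients. The first is a divisibility condition forced by double zeros at roots of unity (Lemma \ref{double}). The second is that the uniform distributions on two suitable complete residue systems modulo $p^k$ can be coupled so that their sum is uniform modulo $p^{k+1}$ (Lemma \ref{coupling}).

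Section \ref{prelim} contains these two lemmas and the tools for passing from one group to another. In Section \ref{ranktwo} we carry out the construction and prove Theorems \ref{finite} and \ref{main}. Section \ref{fields} deals with positive characteristic and contains the proofs of Theorem \ref{local} and Corollary \ref{cyclic}.

\section{Preliminaries}\label{prelim}

Throughout, $p$ is a prime, $\Zp$ is the ring of $p$-adic integers, $\sharp A$ is the cardinality of $A$, and
$$[m]:=\{0,1,\dots,m-1\},\qquad f[m]:=\{0,f,\dots,(m-1)f\}.$$
We shall use Hoeffding's inequality \cite{Hoeffding}: if $S$ is a sum of $m$ independent random variables with values in $[0,c]$ and $t>0$, then each of the events $S-\mathbb{E}S\ge t$ and $S-\mathbb{E}S\le -t$ has probability at most $\exp(-2t^2/(mc^2))$.

\subsection{Spectral sets and tiles in finite groups}
Let $G$ be a finite Abelian group. We write the dual group $\widehat G$ additively and denote by $\langle\xi,x\rangle$ the value of $\xi\in\widehat G$ at $x\in G$. The dual of $\widehat G$ is identified with $G$. The dual of $(\Z/L\Z)^r$ is identified with $(\Z/L\Z)^r$ by $\langle\xi,x\rangle=e^{2\pi i\,\xi\cdot x/L}$. For $A\subset G$, put
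$$\ft{A}(\xi)=\sum_{x\in A}\overline{\langle\xi,x\rangle}.$$

A set $\Lambda\subset\widehat G$ is a spectrum of $A$ exactly when $\sharp\Lambda=\sharp A$ and $\ft{A}(\lambda-\lambda')=0$ for all distinct $\lambda,\lambda'\in\Lambda$. In that case the square matrix $(\langle\lambda,x\rangle)_{\lambda\in\Lambda,x\in A}$ is a multiple of a unitary matrix. So $A$ is also a spectrum of $\Lambda$, that is,
\begin{equation}\label{spec}
\ft{\Lambda}=0\quad\text{on } (A-A)\setminus\{0\}.
\end{equation}
We write $A\oplus T=G$ when $T$ is a tiling complement of $A$. This implies $\sharp A\cdot\sharp T=\sharp G$, $(A-A)\cap(T-T)=\{0\}$ and
\begin{equation}\label{tile}
\ft{A}\cdot\ft{T}=0\quad\text{on }\widehat G\setminus\{0\}.
\end{equation}
Translating $A$ changes neither its spectra nor its tiling complements.

\begin{lemma}\label{layers}
Let $G$ be a subgroup of index $k$ of a finite Abelian group $G'$, with coset representatives $x_1,\dots,x_k$. Let $A_1,\dots,A_k\subset G$ and $C=\bigsqcup_i(x_i+A_i)$.\\
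\indent {\rm (a)} A common tiling complement of the $A_i$ in $G$ is a tiling complement of $C$ in $G'$.\\
\indent {\rm (b)} If $B\subset\widehat G$ is a common spectrum of the $A_i$, then the set $\widetilde B$ of all characters of $G'$ whose restriction to $G$ lies in $B$ is a spectrum of $C$. Moreover $\ft{\widetilde B}=k\,\ft{B}$ on $G$.
\end{lemma}

\begin{proof}
Part (a) is checked coset by coset. In (b), each character of $G$ has $k$ extensions. This gives the last formula and $\sharp\widetilde B=\sharp C$. If $\xi$ is the difference of two distinct elements of $\widetilde B$, then
$$\ft{C}(\xi)=\sum_i\overline{\langle\xi,x_i\rangle}\,\ft{A_i}(\xi).$$
If $\xi$ is nontrivial on $G$, every term vanishes. Otherwise $\xi$ is a nontrivial character of $G'/G$, and the sum equals $\sharp B\sum_i\overline{\langle\xi,x_i\rangle}=0$.
\end{proof}

\subsection{Compact open sets and finite quotients}
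The following reduction is standard; for $\Qp$ it appears in \cite{FFS}.

\begin{lemma}\label{lift}
Let $U$ be a compact open subgroup of a locally compact Abelian group $\mathcal G$, and let $\pi$ be a continuous homomorphism from $U$ onto a finite group $G$. Let $\emptyset\ne C\subset G$. Then the compact open set $\Omega=\pi^{-1}(C)$ tiles $\mathcal G$ if and only if $C$ tiles $G$, and $\Omega$ is spectral in $\mathcal G$ if and only if $C$ is spectral in $G$.
\end{lemma}

\begin{proof}
Let $U_0=\ker\pi$. If $C\oplus T=G$, lift each point of $T$ to $U$ and add a set of representatives of $\mathcal G/U$. This gives a tiling complement of $\Omega$. Conversely, suppose that $\sum_{t\in T}1_\Omega(x-t)=1$ almost everywhere. The sum is constant on the cosets of the open subgroup $U_0$, so it equals $1$ everywhere. For $x\in U$ only the points $t\in U$ contribute. Hence $C\oplus\pi(T\cap U)=G$.

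Under the action of $U_0$ by translation, $L^2(\Omega)$ is the orthogonal sum of the spaces
$$V_\rho=\{f: f(x+u)=\rho(u)f(x)\text{ for all }u\in U_0\},\qquad \rho\in\widehat{U_0}.$$
Each character of $\mathcal G$, restricted to $\Omega$, lies in one of these spaces. Multiplication by a character of $\mathcal G$ extending $\rho$ is a unitary map from the space $V_1$ of $U_0$-invariant functions onto $V_\rho$. So $\Omega$ is spectral if and only if $V_1$ has an orthogonal basis of characters trivial on $U_0$. Now $V_1$ is identified with $L^2(C)$, and the restrictions to $U$ of these characters are exactly the characters of $U/U_0\simeq G$.
\end{proof}

\subsection{From a family of sets to a single set}
The layer constructions of \cite{KMtiles,Zhang2} take the direct product with a new cyclic group, which for $p$-groups increases the rank. The following version allows an arbitrary extension.

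\begin{lemma}\label{family}
Let $G$ be a nontrivial finite Abelian group and let $\A$ be a nonempty family of $m$-element subsets of $G$, $m\ge1$. There is an integer $k_0$ such that every finite Abelian group $G'$ containing $G$ with index $k\ge k_0$ has a subset $C$ with the following properties:\\
\indent {\rm (a)} $C$ tiles $G'$ if and only if the sets in $\A$ have a common tiling complement in $G$;\\
\indent {\rm (b)} $C$ is spectral if and only if the sets in $\A$ have a common spectrum in $\widehat G$.
\end{lemma}

\begin{proof}
Fix coset representatives $x_1,\dots,x_k$, and a set $W\subset\widehat{G'}$ consisting of exactly one extension of each character of $G$. Choose $(A_i,g_i)\in\A\times G$, $1\le i\le k$, independently and uniformly at random, and set
$$C=\bigsqcup_{i=1}^k(x_i+g_i+A_i).$$
We claim that the following hold with probability tending to $1$ as $k\to\infty$, uniformly in $G'$:
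\begin{itemize}
\item[(i)] every $A\in\A$ is one of the $A_i$;
\item[(ii)] $G'\setminus G\subset C-C$;
\item[(iii)] if $\xi\in (W-W)\setminus\{0\}$ and $\ft{C}(\xi)=0$, then $\ft{A}(\xi)=0$ for all $A\in\A$.
\end{itemize}

This is clear for (i). For (ii), fix $x\in G'\setminus G$. Translation by $x$ permutes the cosets of $G$ without fixed points. So there are at least $k/3$ disjoint pairs of cosets of the form $\{Q,Q+x\}$. For each pair, the probability that some $c\in C\cap Q$ satisfies $c+x\in C$ is at least $1/\sharp G$, and these events are independent. Thus (ii) fails with probability at most $k\,\sharp G\,(1-1/\sharp G)^{k/3}$.

For (iii), fix $\xi\in(W-W)\setminus\{0\}$ such that $\ft{A}(\xi)\neq0$ for some $A\in\A$. Then
$$\ft{C}(\xi)=\sum_{i=1}^k\overline{\langle\xi,x_i+g_i\rangle}\,\ft{A_i}(\xi).$$
The terms are independent and bounded by $m$. They have mean zero, because $\xi$ is nontrivial on $G$. Their common second absolute moment is positive and depends only on the restriction of $\xi$ to $G$, so it is at least some $\sigma^2>0$ depending only on $G$ and $\A$. Hence the real part or the imaginary part of the sum has variance $s^2\ge k\sigma^2/2$. The Berry--Esseen theorem \cite[XVI.5]{Feller} shows that the distribution function of this part is uniformly within $O(m/s)$ of a normal distribution function. So $\ft{C}(\xi)=0$ has probability $O(m/(\sigma\sqrt k))$. There are at most $(\sharp G)^2$ choices of $\xi$, and the claim follows.

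Fix $C$ satisfying (i)--(iii). The `if' parts of (a) and (b) follow from Lemma \ref{layers}. Suppose that $C\oplus T=G'$ with $0\in T$. By (ii), $T\subset G$. Then $A_i\oplus T=G$ for all $i$, and (i) gives (a).

Suppose that $\Lambda$ is a spectrum of $C$. The average of $\sharp((\Lambda-\tau)\cap W)$ over $\tau\in\widehat{G'}$ equals $km\cdot\sharp G/\sharp G'=m$. So $W$ contains $m$ characters whose nonzero differences are zeros of $\ft{C}$. By (iii), their restrictions to $G$ form a spectrum of every $A\in\A$.
\end{proof}

Let us call a set $T\subset G$ a {\em seed} if it is both a tile and a spectral set, its tiling complements have no common spectrum, and its spectra have no common tiling complement in $\widehat G$.

\begin{corollary}\label{seed}
Suppose that $G$ contains a seed. Then every sufficiently large finite Abelian group with a subgroup isomorphic to $G$ contains a tile which is not spectral and a spectral set which is not a tile.
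\end{corollary}

\begin{proof}
Let $T$ be a seed. Apply Lemma \ref{family} first to the tiling complements of $T$, which have the common tiling complement $T$. Then apply it in $\widehat G\simeq G$ to the spectra of $T$, which have the common spectrum $T$.
\end{proof}

\subsection{Double zeros at roots of unity}
If a polynomial with integer coefficients vanishes at roots of unity of $\kappa$ different orders $p^i>1$, then its value at $1$ is divisible by $p^\kappa$. Indeed, it is divisible in $\Z[z]$ by a product of $\kappa$ cyclotomic polynomials $\Phi_{p^i}$, and $\Phi_{p^i}(1)=p$. This fact underlies the one-dimensional theory \cite{CM,FFS}. In dimension two we apply it to a quotient of polynomials.

\begin{lemma}\label{double}
Let $L$ be a power of $p$, let $\mu$ be a positive integer, and let $J$ be a set of $\kappa$ powers of $p$, all less than $L$. Let $\Gamma$ be a multiset of $\mu L$ points of $(\Z/L\Z)^2$, and put
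$$\widehat\Gamma(\alpha,\beta)=\sum_{(\xi,\eta)\in\Gamma}e^{-2\pi i(\alpha\xi+\beta\eta)/L}.$$
Suppose that $\widehat\Gamma(\alpha,\beta)=0$ whenever $\alpha\in J$, or $\beta\in J$, or $\alpha=\beta\ne0$ in $\Z/L\Z$. Then $p^\kappa$ divides $\mu$.
\end{lemma}

\begin{proof}
Represent the points of $\Gamma$ in $[L]^2$. Let
$$P(z,w)=\sum_{(\xi,\eta)\in\Gamma}z^\xi w^\eta,\qquad f(z)=P(z,z).$$
Take $\alpha\in J$ and $\theta=e^{-2\pi i\alpha/L}$. The polynomials $P(\theta,w)$ and $P(z,\theta)$ have degree less than $L$ and vanish at all $L$-th roots of unity, so they are zero. Hence both partial derivatives of $P$ vanish at $(\theta,\theta)$, and $f(\theta)=f'(\theta)=0$.

Let $u(z)=1+z+\dots+z^{L-1}$. By hypothesis, $f-\mu u$ vanishes at all $L$-th roots of unity. So $f-\mu u=(z^L-1)q$ for some $q\in\Z[z]$, that is,
$$f(z)=u(z)\,h(z),\qquad h(z)=\mu+(z-1)q(z).$$
Since $\theta$ is a simple root of $u$, we get $h(\theta)=0$. The $\kappa$ numbers $\theta$ have different orders $p^i>1$. Therefore $p^\kappa$ divides $h(1)=\mu$.
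\end{proof}

\subsection{Couplings of two residue systems}
Let $n$ and $\mu$ be powers of $p$, and let $N=pn$. An {\em $(n,\mu)$-coupling} consists of two complete residue systems $X,Y\subset[N]$ modulo $n$ and a function $\nu:X\times Y\to\{0,1,2,\dots\}$ such that
\begin{equation}\label{marg}
\sum_{y\in Y}\nu(x_0,y)=\sum_{x\in X}\nu(x,y_0)=p\mu,\qquad
\sum_{x+y\equiv s\ (\mathrm{mod}\ N)}\nu(x,y)=\mu
\end{equation}
for all $x_0\in X$, $y_0\in Y$ and $s\in\Z/N\Z$.

\begin{example}\label{two}
For $p=2$, $X=\{0,1,2,3\}$ and $Y=\{0,1,3,6\}$, the following table is a $(4,2)$-coupling.
$$
\begin{array}{c|cccc}
\nu & y=0&y=1&y=3&y=6\\ \hline
x=0&1&2&0&1\\
x=1&0&1&1&2\\
x=2&1&0&2&1\\
x=3&2&1&1&0
\end{array}
$$
Every row and every column has sum $4$, and every value of $x+y$ modulo $8$ has total weight $2$.
\end{example}

\begin{lemma}\label{coupling}
For every prime $p$ there exists a $(p^{20},p^{35})$-coupling.
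\end{lemma}

\begin{proof}
Put $n=p^{20}$, $N=pn$ and $R=p^{14}$, and let $I$ be the subgroup $n\Z/N\Z$ of order $p$. We choose $X$ and $Y$ at random, so that constant weights nearly work, and then correct the error.

{\em Step I: choice of $X$ and $Y$.} For every $a\in\Z/n\Z$, choose $x_a$ and $y_a$ uniformly among the $p$ elements of $\Z/N\Z$ congruent to $a$ modulo $n$, all choices being independent. For $s\in\Z/N\Z$, let
$$r(s)=\sharp\{(a,b):x_a+y_b=s\},\qquad \Delta(s)=r(s)-n/p.$$
Each residue modulo $n$ equals $a+b$ for exactly $n$ pairs $(a,b)$. Hence
\begin{equation}\label{mean}
\sum_{j\in I}\Delta(s+j)=0\qquad\text{for all } s.
\end{equation}
Define the {\em type} of a pair $(a,b)$ as
$$(x_a+y_b,\ x_{a+1}-x_a-1,\ y_{b+1}-y_b-1)\in(\Z/N\Z)\times I\times I.$$

The variable $r(s)$ is binomial with parameters $n$ and $1/p$. So $|\Delta(s)|>R$ has probability at most $2e^{-2R^2/n}=2e^{-2p^8}$.

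Next fix a type $(s,j,k)$. Consider the $\lfloor n/2\rfloor$ pairs $(a,b)$ with $a\in2[\lfloor n/2\rfloor]$ and $b\equiv s-a \pmod n$. Their types depend on disjoint sets of variables, and each equals $(s,j,k)$ with probability $p^{-3}$. The expected number of these pairs of type $(s,j,k)$ is at least $n/(3p^3)$, which exceeds $R\le n/(8p^3)$ by at least $n/(5p^3)$. So the probability that fewer than $R$ pairs have this type is at most $e^{-4n/(25p^6)}\le e^{-2p^8}$.

Since $(2+p^2)Ne^{-2p^8}<1$, we can fix $X=\{x_a\}$ and $Y=\{y_b\}$ such that $|\Delta|\le R$ everywhere and every type is taken by at least $R$ pairs.

{\em Step II: the weights.} Let $\mathcal P$ be a set containing exactly $R$ pairs of each type. With $\delta_{(x,y)}$ denoting the indicator function of a point of $X\times Y$, put
$$\psi_{a,b}=\delta_{(x_a,y_b)}-\delta_{(x_{a+1},y_b)}-\delta_{(x_a,y_{b+1})}+\delta_{(x_{a+1},y_{b+1})},$$
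$$\nu=p^2R-\sum_{(a,b)\in\mathcal P}\Delta(x_a+y_b)\,\psi_{a,b}.$$
The function $\nu$ is integer valued. Each point of $X\times Y$ lies in the support of at most four of the $\psi_{a,b}$, so $\nu\ge p^2R-4R\ge0$. All row sums and column sums of $\psi_{a,b}$ vanish, so those of $\nu$ equal $p^2Rn$.

If $(a,b)$ has type $(s,j,k)$, then $x+y$ takes the values $s$, $s+1+j$, $s+1+k$ and $s+2+j+k$ at the four points in the definition of $\psi_{a,b}$. Therefore, for $t\in\Z/N\Z$,
\begin{multline*}
\sum_{x+y=t}\nu(x,y)=p^2R\,r(t)-R\sum_{j,k\in I}\big(\Delta(t)-\Delta(t-1-j)\\
-\Delta(t-1-k)+\Delta(t-2-j-k)\big).
\end{multline*}
By (\ref{mean}), this equals $p^2R\,(r(t)-\Delta(t))=pRn$. Thus (\ref{marg}) holds with $\mu=pRn=p^{35}$.
\end{proof}

\section{Spectral sets and tiles in $\Z/p^a\Z\times\Z/p^b\Z$ and in $\Qp^d$}\label{ranktwo}

In this section we turn a coupling into a seed. Fix an $(n,\mu)$-coupling $(X,Y,\nu)$, and put
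$$N=pn,\qquad M=p\mu N,\qquad L=pM,\qquad H=(\Z/L\Z)^2.$$
The elements of $X$ and $Y$ are regarded as integers in $[N]$.

\subsection{The sets associated with a coupling}
Let $E$ be a set with two maps $x:E\to X$ and $y:E\to Y$, such that $(x(e),y(e))$ takes each value $(x_0,y_0)$ exactly $\nu(x_0,y_0)$ times. Thus $\sharp E=\mu N$. By (\ref{marg}), we can choose maps $z:E\to[p\mu]$ and $v:E\to[p]$ such that
\begin{itemize}
\item[(i)] $e\mapsto(x(e),z(e))$ is a bijection from $E$ onto $X\times[p\mu]$;
\item[(ii)] $e\mapsto(y(e),v(e))$ takes each value in $Y\times[p]$ exactly $\mu$ times.
\end{itemize}
Regard $e$ as an edge joining $(y(e),v(e))\in Y\times[p]$ to $x(e)+y(e)\in\Z/N\Z$. By (ii) and (\ref{marg}), this bipartite multigraph is regular of degree $\mu$. By K\H{o}nig's theorem, it is a disjoint union of $\mu$ perfect matchings. In other words, $E=\bigsqcup_{g\in[\mu]}E_g$, where
\begin{itemize}
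\item[(iii)] on each $E_g$, the map $e\mapsto(y(e),v(e))$ is a bijection onto $Y\times[p]$, and the map $e\mapsto x(e)+y(e)$ is a bijection onto $\Z/N\Z$.
\end{itemize}
For $e\in E$ and $i,j\in[p]$, define
\begin{equation}\label{points}
t(e,i,j)=\big(x(e)+y(e)+Nz(e)+Mi,\ \ y(e)+nj+Mv(e)\big)\in H,
\end{equation}
and let
$$T_g=\{t(e,i,j):e\in E_g,\ i,j\in[p]\},\qquad g\in[\mu].$$
Call a subset of $\Z/L\Z$ {\em admissible} if it has the form $S_0+M[p]$, where $S_0$ is a complete residue system modulo $N$. Admissible sets are $p$-homogeneous in the sense of \cite{FFS}.

\begin{lemma}\label{proj}
{\rm (a)} The sets $T_g$ are disjoint, and $(\alpha,\beta)\mapsto\alpha-\beta$ maps their union bijectively onto $\Z/L\Z$.\\
\indent {\rm (b)} The projection of $T_g$ to the first coordinate is admissible, and every nonempty fibre $\{\beta:(\alpha,\beta)\in T_g\}$ is a translate of $n[p]$.\\
\indent {\rm (c)} The projection of $T_g$ to the second coordinate is admissible, and every nonempty fibre $\{\alpha:(\alpha,\beta)\in T_g\}$ is a translate of $M[p]$.
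\end{lemma}

\begin{proof}
(a) The difference of the two coordinates in (\ref{points}) is
$$x(e)-nj+Nz(e)+M(i-v(e)).$$
Its residue modulo $n$ determines $x(e)$. Then its residue modulo $N$ determines $j$. Then its residue modulo $M$ determines $z(e)$, and hence $e$ by (i). Finally its residue modulo $L$ determines $i$. Since there are $p^2\mu N=L$ triples $(e,i,j)$, this proves (a).

(b) By (iii), the numbers $x(e)+y(e)+Nz(e)$, $e\in E_g$, form a complete residue system modulo $N$. So the projection is admissible, and the first coordinate determines $e\in E_g$ and $i$. Only $j$ varies along a fibre.

(c) By (iii), the projection is $Y+n[p]+M[p]$, and $Y+n[p]$ is a complete residue system modulo $N$. The second coordinate determines $y(e)$, $j$ and $v(e)$ in turn, and hence $e\in E_g$. Only $i$ varies along a fibre.
\end{proof}

\subsection{Common tiling complements and common spectra}
Let
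$$J=\{N,pN,p^2N,\dots,\mu N\},\qquad
\mathcal Z=\{(\alpha,\beta)\in H:\alpha\in J\text{ or }\beta\in J\}.$$
Note that $p^{\sharp J}=p\mu$ and that $0\notin\mathcal Z$.

\begin{lemma}\label{many}
Let $h\in\mathcal Z$. Then the sets $T_g$, $g\in[\mu]$, have\\
\indent {\rm (a)} a common tiling complement $A\subset H$ with $h\in A-A$;\\
\indent {\rm (b)} a common spectrum $B\subset\widehat H$ with $\ft{B}(h)\ne0$.
\end{lemma}

\begin{proof}
We begin with some facts about $\Z/L\Z$. If $pf$ divides $L$, then $F=f[p]$ has the tiling complement $F'=[f]+pf[L/(pf)]$ and the spectrum $F^*=(L/(pf))[p]$. This applies to $f=n$ and to $f=M$.

Let $S$ be admissible. Since $N[p\mu]\oplus M[p]=N\Z/L\Z$, we have
\begin{equation}\label{Stile}
S\oplus N[p\mu]=\Z/L\Z.
\end{equation}
Moreover, the set
$$S^*=[p]+(L/N)[N],$$
which does not depend on $S$, is a spectrum of $S$. Indeed, $L/N=p^2\mu$, so $\sharp S^*=pN=\sharp S$. A difference $\xi$ of two distinct elements of $S^*$ is either prime to $p$ or a nonzero multiple of $L/N$. In the first case $\ft{S}(\xi)=0$ because $S$ is invariant under translation by $M=L/p$. In the second case $\ft{S}(\xi)=0$ because $S$ is equidistributed modulo $N$. We also have
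\begin{equation}\label{nonzero}
\ft{S^*}(Nl)=N\sum_{c=0}^{p-1}e^{-2\pi i cl/(p^2\mu)}\ne0\qquad\text{for }0<l<p\mu,
\end{equation}
since this geometric sum can vanish only if $p\mu$ divides $l$.

Now let $h=(\alpha,\beta)$. Suppose that $\alpha\in J$, so that $\alpha=Nl_0$ with $0<l_0<p\mu$, and take $F=n[p]$. Fix $g$, and let $S$ be the projection of $T_g$ to the first coordinate.

(a) Put $\varphi(l_0)=\beta$ and $\varphi(l)=0$ for $l\neq l_0$, and let
$$A=\bigsqcup_{l\in[p\mu]}\{Nl\}\times(\varphi(l)+F').$$
This set does not depend on $g$, and it contains $0$ and $h$. By Lemma \ref{proj}(b), $T_g\oplus(\{0\}\times F')=S\times\Z/L\Z$. Together with (\ref{Stile}), this gives $T_g\oplus A=H$.

(b) For any map $\phi:F^*\to\Z/L\Z$, let
$$B=\{(\xi+\phi(\eta),\eta):\xi\in S^*,\ \eta\in F^*\}.$$
Then $\sharp B=p^2N=\sharp T_g$. Consider two distinct points of $B$, with parameters $(\xi,\eta)$ and $(\xi',\eta')$, and evaluate $\ft{T_g}$ at their difference. If $\eta\ne\eta'$, the sum over each fibre in Lemma \ref{proj}(b) vanishes. If $\eta=\eta'$, we get $p\,\ft{S}(\xi-\xi')=0$. So $B$ is a spectrum of every $T_g$. Finally,
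$$\ft{B}(h)=\ft{S^*}(\alpha)\sum_{\eta\in F^*}e^{-2\pi i(\alpha\phi(\eta)+\beta\eta)/L}.$$
The first factor is nonzero by (\ref{nonzero}). Adding $1$ to $\phi(0)$ changes the second factor, because $\alpha\ne0$. So $\ft{B}(h)\ne0$ for some $\phi$.

If $\beta\in J$, the same proof applies with the coordinates exchanged, with $F=M[p]$, and with Lemma \ref{proj}(c) in place of Lemma \ref{proj}(b).
\end{proof}

\subsection{A seed of rank two}
Let $G=\Z/\mu L\Z\times\Z/L\Z$. The map
$$\iota:H\to G,\qquad\iota(\alpha,\beta)=(\mu\beta,\ \alpha-\beta),$$
is an injective homomorphism. Its image has index $\mu$, with coset representatives $(g,0)$, $g\in[\mu]$. Define
$$T=\bigsqcup_{g\in[\mu]}\big((g,0)+\iota(T_g)\big),\qquad D=(\Z/\mu L\Z)\times\{0\}.$$

\begin{proposition}\label{key}
The set $T$ is a seed in $G$.
\end{proposition}

\begin{proof}
By Lemma \ref{proj}(a), $T$ meets each coset of $D$ exactly once. So $D$ is a tiling complement of $T$, and the annihilator $D^\perp\subset\widehat G$ is a spectrum of $T$.

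We claim that no set $\Lambda\subset\widehat G$ satisfies
\begin{equation}\label{impossible}
\sharp\Lambda=\mu L\qquad\text{and}\qquad\ft{\Lambda}=0\ \text{ on }\ (D\setminus\{0\})\cup\iota(\mathcal Z).
\end{equation}
Suppose that $\Lambda$ does. Composing its characters with $\iota$ gives a multiset $\Gamma$ of $\mu L$ characters of $H$, with $\widehat\Gamma=\ft{\Lambda}\circ\iota$. Thus $\widehat\Gamma$ vanishes on $\mathcal Z$. It also vanishes at $(\alpha,\alpha)$ for $\alpha\ne0$, because $\iota(\alpha,\alpha)\in D\setminus\{0\}$. By Lemma \ref{double}, $p^{\sharp J}=p\mu$ divides $\mu$. This contradiction proves the claim.

Suppose that $\Lambda$ is a spectrum of every tiling complement of $T$. It is a spectrum of $D$, so $\sharp\Lambda=\mu L$, and $\ft{\Lambda}$ vanishes on $D\setminus\{0\}$ by (\ref{spec}). Given $h\in\mathcal Z$, take $A$ as in Lemma \ref{many}(a). By Lemma \ref{layers}(a), $\iota(A)$ is a tiling complement of $T$. So $\ft{\Lambda}(\iota(h))=0$ by (\ref{spec}). Hence $\Lambda$ satisfies (\ref{impossible}), which is impossible.

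Suppose that $\Lambda$ is a tiling complement in $\widehat G$ of every spectrum of $T$. Then $D^\perp\oplus\Lambda=\widehat G$, so $\sharp\Lambda=\mu L$. Since $\ft{D^\perp}=L$ on $D$, (\ref{tile}) shows that $\ft{\Lambda}$ vanishes on $D\setminus\{0\}$. Given $h\in\mathcal Z$, take $B$ as in Lemma \ref{many}(b). By Lemma \ref{layers}(b), with $H$ identified with $\iota(H)$, the set $T$ has a spectrum $\widetilde B$ such that
$$\ft{\widetilde B}(\iota(h))=\mu\,\ft{B}(h)\ne0.$$
So $\ft{\Lambda}(\iota(h))=0$ by (\ref{tile}). Again $\Lambda$ satisfies (\ref{impossible}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
We have $L=p^3n\mu$. The coupling of Lemma \ref{coupling} gives $L=p^{58}$, and Proposition \ref{key} yields a seed in
\begin{equation}\label{group}
\Z/p^{93}\Z\times\Z/p^{58}\Z.
\end{equation}
For $p=2$, Example \ref{two} yields a seed in $\Z/2^7\Z\times\Z/2^6\Z$. The assertion about finite groups now follows from Corollary \ref{seed}. The assertion about $\Qp\times\Z/p^b\Z$ follows from Lemma \ref{lift}, applied to the reduction map from $\Zp\times\Z/p^b\Z$ onto $\Z/p^a\Z\times\Z/p^b\Z$.
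\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $d\ge2$, reduction of the first two coordinates maps the compact open subgroup $\Zp^d$ of $\Qp^d$ continuously onto $\Z/p^a\Z\times\Z/p^{58}\Z$. Apply Theorem \ref{finite} and Lemma \ref{lift}.
\end{proof}

\section{Spectral sets and tiles over local fields}\label{fields}

In characteristic $p$ the relevant finite groups are the vector spaces $\F_p^r$. These are known to contain spectral sets which do not tile when $r$ is large \cite{Tao,Aten}, and tiles without spectra are known for particular primes, as recalled in the introduction. We give a short argument which covers both implications and all primes. It rests on a forbidden-distance estimate of the kind proved by Frankl and Wilson \cite{FW} and by Frankl and R\"odl \cite{FR}. We derive the case that we need from the rank argument of Croot, Lev and Pach \cite{CLP}.

The {\em weight} of a vector is the number of its nonzero coordinates.

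\begin{proposition}\label{hamming}
Let $r=(p^m-1)/(p-1)$. If $m$ is sufficiently large, then the set $T$ of vectors of weight at most $1$ is a seed in $\F_p^r$.
\end{proposition}

\begin{proof}
Put $\ell=p^{m-1}$, so that $r<2\ell$ and $r-\ell=(r-1)/p$. Let $Q$ be any $m\times r$ matrix whose columns consist of one nonzero vector from each line through $0$ in $\F_p^m$. Then $Q$ maps $T$ bijectively onto $\F_p^m$. So the Hamming code $\ker Q$ is a tiling complement of $T$, and the row space $V_Q=(\ker Q)^\perp$ is a spectrum of $T$.

Exactly $\ell$ lines through $0$ are not contained in a given linear hyperplane of $\F_p^m$. So every nonzero vector of $V_Q$ has weight $\ell$. By permuting and rescaling the columns of $Q$, we see that every vector of weight $\ell$ lies in some $V_Q$.

Suppose that $\Lambda$ is a common spectrum of all the spaces $\ker Q$, or a common tiling complement of all the spaces $V_Q$. In both cases $\sharp\Lambda=p^{r-m}$ and $(\Lambda-\Lambda)\cap V_Q=\{0\}$ for all $Q$. Hence $\Lambda-\Lambda$ contains no vector of weight $\ell$. We show that this is impossible for large $m$.

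Let $\sigma_j$ be the $j$-th elementary symmetric polynomial, and consider
$$P(z)=\sum_{j=0}^{\ell-1}(-1)^j\sigma_j(z_1^{p-1},\dots,z_r^{p-1})\in\F_p[z_1,\dots,z_r].$$
We have $P(0)=1$. At a vector of weight $w\ge1$, the value of $P$ is
$$\sum_{j=0}^{\ell-1}(-1)^j\binom wj=(-1)^{\ell-1}\binom{w-1}{\ell-1}.$$
By Lucas' theorem this is zero in $\F_p$ unless $\ell$ divides $w$, that is, unless $w=\ell$. So $(P(\lambda-\lambda'))_{\lambda,\lambda'\in\Lambda}$ is the identity matrix.

Each monomial of $P(\lambda-\lambda')$ has degree at most $(p-1)\ell/2$ in $\lambda$ or in $\lambda'$. Using $c^p=c$ in $\F_p$, we may assume that all exponents lie in $[p]$. Grouping the terms according to their factor of low degree, we find that the rank of the matrix is at most
$$2\,\sharp\{\gamma\in[p]^r:\gamma_1+\dots+\gamma_r\le(p-1)\ell/2\}\le 2p^r\exp\Big(-\frac{(r-\ell)^2}{2r}\Big),$$
by Hoeffding's inequality. Since the rank equals $p^{r-m}$, we obtain
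$$\frac1{1+(p-1)r}=p^{-m}\le2\exp\Big(-\frac{(r-1)^2}{2p^2r}\Big).$$
This is false for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By \cite[Theorem 1.1]{FFLS}, a Borel subset of $\Qp$ of positive and finite measure is spectral if and only if it is a tile. This is (d)$\Rightarrow$(c), and (c) clearly implies (a) and (b). Assume that (d) fails. We show that (a) and (b) both fail.

If $K$ has characteristic zero, it is a finite extension of some $\Qp$. Then $K^d$ is isomorphic as a topological group to $\Qp^{d'}$ with $d'=d\,[K:\Qp]\ge2$, and Theorem \ref{main} applies.

If $K$ has characteristic $p$, then $K=\F_q((t))$ for a power $q$ of $p$. The compact open subgroup $\F_q[[t]]^d$ maps continuously onto $\F_p^s$ for every $s$. For large $s$, both implications fail in $\F_p^s$, by Proposition \ref{hamming} and Corollary \ref{seed}. We conclude by Lemma \ref{lift}.
\end{proof}

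\begin{proof}[Proof of Corollary \ref{cyclic}]
Fix $r$ such that $\F_p^r$ contains a seed. Let
$$G'=\Z/p^{a_1}\Z\times\dots\times\Z/p^{a_s}\Z,\qquad a_1\ge\dots\ge a_s\ge1,$$
and suppose that $G'$ has no cyclic subgroup of index at most $c_p$, where $c_p\ge p^{93r}$. Then $\sharp G'>c_p$ and $a_2+\dots+a_s>93r$. So $s\ge r$ or $a_2\ge93$. Accordingly, $G'$ contains a copy of $\F_p^r$ or of the group (\ref{group}). Both groups contain seeds, so Corollary \ref{seed} applies once $c_p$ is large enough.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aten} C. Aten et al., {\em Tiling sets and spectral sets over finite fields}, J. Funct. Anal. 273 (2017), 2547--2577.

\bibitem{CM} E. M. Coven and A. Meyerowitz, {\em Tiling the integers with translates of one finite set}, J. Algebra 212 (1999), 161--174.

\bibitem{CLP} E. Croot, V. F. Lev and P. P. Pach, {\em Progression-free sets in $\Z_4^n$ are exponentially small}, Ann. of Math. 185 (2017), 331--337.

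\bibitem{FFLS} A. H. Fan, S. L. Fan, L. M. Liao and R. X. Shi, {\em Fuglede's conjecture holds in $\Qp$}, Math. Ann. 375 (2019), 315--341.

\bibitem{FFS} A. H. Fan, S. L. Fan and R. X. Shi, {\em Compact open spectral sets in $\Qp$}, J. Funct. Anal. 271 (2016), 3628--3661.

\bibitem{FKL} S. L. Fan, M. Kadir and P. S. Li, {\em The structure of tiles in $\Z_{p^n}\times\Z_q$ and $\Z_{p^n}\times\Z_p$}, arXiv:2411.02696.

\bibitem{FMM} B. Farkas, M. Matolcsi and P. M\'ora, {\em On Fuglede's conjecture and the existence of universal spectra}, J. Fourier Anal. Appl. 12 (2006), 483--494.

\bibitem{Feller} W. Feller, {\em An Introduction to Probability Theory and Its Applications}, Vol. II, 2nd ed., Wiley, 1971.

\bibitem{FS} S. Ferguson and N. Sothanaphan, {\em Fuglede's conjecture fails in 4 dimensions over odd prime fields}, Discrete Math. 343 (2020), 111507.

\bibitem{FR} P. Frankl and V. R\"odl, {\em Forbidden intersections}, Trans. Amer. Math. Soc. 300 (1987), 259--286.

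\bibitem{FW} P. Frankl and R. M. Wilson, {\em Intersection theorems with geometric consequences}, Combinatorica 1 (1981), 357--368.

\bibitem{Fuglede} B. Fuglede, {\em Commuting self-adjoint partial differential operators and a group theoretic problem}, J. Funct. Anal. 16 (1974), 101--121.

\bibitem{Hoeffding} W. Hoeffding, {\em Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. 58 (1963), 13--30.

\bibitem{IMP} A. Iosevich, A. Mayeli and J. Pakianathan, {\em The Fuglede conjecture holds in $\Z_p\times\Z_p$}, Anal. PDE 10 (2017), 757--764.

\bibitem{Kadowaki} A. Kadowaki, {\em Fuglede's conjecture holds in $\F_2^7$}, arXiv:2610.24022.

\bibitem{KMhadamard} M. N. Kolountzakis and M. Matolcsi, {\em Complex Hadamard matrices and the spectral set conjecture}, Collect. Math. Vol. Extra (2006), 281--291.

\bibitem{KMtiles} M. N. Kolountzakis and M. Matolcsi, {\em Tiles with no spectra}, Forum Math. 18 (2006), 519--528.

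\bibitem{LW} J. C. Lagarias and Y. Wang, {\em Spectral sets and factorizations of finite abelian groups}, J. Funct. Anal. 145 (1997), 73--98.

\bibitem{LM} N. Lev and M. Matolcsi, {\em The Fuglede conjecture for convex domains is true in all dimensions}, Acta Math. 228 (2022), 385--420.

\bibitem{Mattheus} S. Mattheus, {\em A counterexample to Fuglede's conjecture in $(\Z/p\Z)^4$ for all odd primes}, arXiv:1904.11537.

\bibitem{Shi} R. X. Shi, {\em On $p$-adic spectral measures}, arXiv:2002.07559.

\bibitem{Tao} T. Tao, {\em Fuglede's conjecture is false in 5 and higher dimensions}, Math. Res. Lett. 11 (2004), 251--258.

\bibitem{Zhang1} T. Zhang, {\em Fuglede's conjecture holds in $\Z_p\times\Z_{p^n}$}, arXiv:2109.08400.

\bibitem{Zhang2} T. Zhang, {\em Both directions of Fuglede's conjecture fail in dimension two}, arXiv:2607.15632.

\bibitem{Zhou} W. Zhou, {\em On tiling and spectral sets in $\Z_{p^2}\times\Z_{p^2}$}, arXiv:2412.18132.

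\end{thebibliography}

\end{document}
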